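\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\title{On the finite degree formula for normalized volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\J}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
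\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove the finite degree formula for normalized volumes of klt
singularities, conjectured by Li, Liu and Xu, for all crepant finite
morphisms. The Galois case is due to Xu and Zhuang. We also treat
non-crepant morphisms, minimizing valuations, and stability thresholds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper removes the Galois assumption from the finite degree formula
for normalized volumes. The key step is an inequality on an arbitrary
finite cover of a klt singularity. The cover itself need not be klt.

\begin{lem}[Main Lemma]\label{main-lem}
Let $f:X\to Y$ be a finite surjective morphism of degree $d$ between
normal varieties of dimension $n$. Let $(Y,B)$ be a klt pair and let
$y\in Y$ be a closed point. Define a $\mathbb Q$-divisor $\Delta$,
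possibly with negative coefficients, by $K_X+\Delta=f^*(K_Y+B)$. Let
$S$ be the semi-local ring of $X$ at $f^{-1}(y)$, and let
$\fa\subset S$ be an ideal whose zero set is $f^{-1}(y)$. Put
$$
c_f(\fa)=\sup\{t\geq 0\mid \Tr_f\J(X,\Delta;\fa^t)\not\subset\fm_y\},
$$
where $\Tr_f:\mathbb C(X)\to\mathbb C(Y)$ is the trace. Then
$$
c_f(\fa)^n\,e(\fa)\geq d\cdot\hvol(y,Y,B).
$$
\end{lem}

From Lemma \ref{main-lem} we deduce the conjecture of Li, Liu and Xu
\cite[Conjecture 6.4]{llx}. For Galois morphisms, and hence for
quasi-\'etale ones, it was proved by Xu and Zhuang
\cite[Theorem 1.3]{xz}. The new case is that of ramified non-Galois
morphisms, whose Galois closure may carry no klt boundary at all
(see Example \ref{example}).

\begin{thm}[Finite degree formula]\label{main-in}
Let $(X,\Delta)$ and $(Y,B)$ be klt pairs, and let $f:X\to Y$ be a
finite surjective morphism such that $K_X+\Delta=f^*(K_Y+B)$. Let
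$x\in X$ and $y\in Y$ be closed points with $f^{-1}(y)=\{x\}$. Then
$$
\hvol(x,X,\Delta)=\deg f\cdot\hvol(y,Y,B).
$$
\end{thm}

The condition $f^{-1}(y)=\{x\}$ just says that $f$ is a finite
morphism of germs. It can always be achieved by passing to \'etale
neighborhoods.

The paper is organized as follows. Section \ref{sec-trace} shows that
the threshold $c_f$ is subadditive. Section \ref{sec-mult} gives a
quantitative convexity inequality for multiplicities. These two results
are combined in Section \ref{sec-main} to prove Lemma \ref{main-lem}.
In Section \ref{sec-cbf}, the canonical bundle formula for finite
morphisms yields an upper bound for volumes, valid without any
crepancy assumption. Section \ref{sec-formula} contains the proof of
Theorem \ref{main-in} and a sharp bound for the degree of a cover with
bounded ramification (Corollary \ref{degree}). In Section
\ref{sec-min}, we decide when the upper bound is attained and compare
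the minimizing valuations. Section \ref{sec-global} gives a global
version for log Fano pairs (Theorem \ref{global}).

\begin{notation}
The ground field is $\mathbb C$, and we follow the terminology of
\cite{km}. A {\em sub-pair} $(X,\Delta)$ consists of a normal variety
and a $\mathbb Q$-divisor such that $K_X+\Delta$ is
$\mathbb Q$-Cartier. It is a {\em pair} if $\Delta$ is effective. For
a finite surjective morphism $f$ we denote the ramification divisor by
$R_f$. The equation $K_X+\Delta=f^*(K_Y+B)$ means that
$R_f+\Delta=f^*B$, and we then call $f$ {\em crepant}.

Valuations are real valued and trivial on $\mathbb C$. A valuation is
{\em divisorial} if it is a positive multiple of $\ord_E$ for a prime
divisor $E$ over $X$. We write $A_{X,\Delta}(v)$ for the log
discrepancy, which is homogeneous in $v$. An {\em extension} of a
valuation $w$ is a valuation whose restriction is exactly $w$.

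Let $S$ be the semi-local ring of $X$ at finitely many closed points,
and let $\fn$ be its Jacobson radical. We call an ideal
{\em $\fn$-primary} if its radical is $\fn$. Its multiplicity
$e(\fa)$ is the sum of the local multiplicities. For nonzero ideals
$\fa_i\subset S$ and real numbers $t_i\geq0$, the fractional ideal
$\J(X,\Delta;\prod\fa_i^{t_i})$ consists of all $h\in\mathbb C(X)$
such that
$$
v(h)+A_{X,\Delta}(v)>\sum_i t_i\,v(\fa_i)
$$
for every divisorial valuation $v$ that is nonnegative on $S$. It is
computed on any log resolution by the usual formula for multiplier
ideals.

Let $(X,\Delta)$ be a klt pair of dimension $n$, and let $v$ be a
valuation centered at a closed point $x$. We put
$\fa_m(v)=\{h\in\mathcal O_{X,x}\mid v(h)\geq m\}$ and
$\vol(v)=\lim n!\,\ell(\mathcal O_{X,x}/\fa_m(v))/m^n$. The
{\em normalized volume} of the singularity is
$$
\hvol(x,X,\Delta)=\inf_v A_{X,\Delta}(v)^n\vol(v),
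$$
where $v$ runs over such valuations of finite log discrepancy. It is
positive by \cite{li2}. We use the following two facts throughout.
\begin{itemize}
\item[(A)] We have
$\hvol(x,X,\Delta)=\inf_\fa\lct(X,\Delta;\fa)^ne(\fa)$, where $\fa$
runs over the $\fm_x$-primary ideals (\cite[Theorem 27]{liu}; see also
\cite{llx}).
\item[(B)] If $(\fa_m)_{m\geq1}$ are $\fn$-primary ideals of $S$ with
$\fa_l\fa_m\subset\fa_{l+m}$, then the limits
$$
e(\fa_\bullet):=\lim_{m\to\infty}\frac{n!\,\ell(S/\fa_m)}{m^n}
=\lim_{m\to\infty}\frac{e(\fa_m)}{m^n}
$$
exist and agree (\cite[Theorem 3.8]{lm} and \cite{cutkosky}, applied
at each maximal ideal).
\end{itemize}
\end{notation}

\section{Traces of multiplier ideals}\label{sec-trace}

We begin with two standard properties of multiplier ideals. Since our
boundaries are not effective, we include the proofs. For the first one,
compare \cite[Section 8]{bst}.

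\begin{lem}\label{trace}
Let $p:(Z,\Theta)\to(X,\Delta)$ be a crepant finite surjective
morphism of sub-pairs. Let $S$ be the semi-local ring of $X$ at
finitely many closed points, and let $S'$ be that of $Z$ at their
inverse image. For every nonzero ideal $\fa\subset S$ and every
$t\geq0$,
$$
\Tr_p\J(Z,\Theta;(\fa S')^t)\subset\J(X,\Delta;\fa^t)
\subset\J(Z,\Theta;(\fa S')^t).
$$
\end{lem}

\begin{proof}
The divisorial valuations $v$ that are nonnegative on $S'$ are exactly
the extensions of the divisorial valuations $w$ that are nonnegative on
$S$. If $v$ extends $w$, then $v(\fa S')=w(\fa)$, and
$A_{Z,\Theta}(v)=A_{X,\Delta}(w)$ by the proof of
\cite[Proposition 5.20]{km}. This gives the second inclusion. Since
$\Tr_ph$ is the sum of the conjugates of $h$, we have
$w(\Tr_ph)\geq\min_v v(h)$, where $v$ runs over the extensions of $w$.
This gives the first inclusion.
\end{proof}

The second one is the summation formula of Musta\c{t}\u{a}
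\cite{mustata} and Takagi \cite{takagi}. The proof by an exact
sequence on a resolution follows \cite{mustata} and \cite{jow}.

\begin{lem}\label{sum}
Let $(X,\Delta)$ be a sub-pair, let $S$ be as above, and let
$\fd_0,\dots,\fd_m$ be nonzero ideals of $S$. For $t>0$,
$$
\J\bigl(X,\Delta;(\fd_0+\dots+\fd_m)^t\bigr)=
\sum_{\substack{t_0+\dots+t_m=t\\ t_i\geq0}}
\J\bigl(X,\Delta;\fd_0^{t_0}\cdots\fd_m^{t_m}\bigr).
$$
\end{lem}

\begin{proof}
The inclusion $\supset$ is clear. By induction, it is enough to prove
$$
\J\bigl(X,\Delta;\mathfrak e\cdot(\mathfrak p+\mathfrak q)^t\bigr)
\subset\sum_{0\leq\lambda\leq t}
\J\bigl(X,\Delta;\mathfrak e\cdot\mathfrak p^\lambda
\mathfrak q^{t-\lambda}\bigr)
$$
for nonzero ideals $\mathfrak p,\mathfrak q$ and a formal product
$\mathfrak e$ of nonzero ideals with nonnegative real exponents.

Take a log resolution $\pi:W\to\Spec S$ of $\Delta$, $\mathfrak e$,
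$\mathfrak p$, $\mathfrak q$ and $\mathfrak p+\mathfrak q$. Let $E$,
$C+P$, $C+Q$ and $C$ be the divisors on $W$ defined by $\mathfrak e$,
$\mathfrak p$, $\mathfrak q$ and $\mathfrak p+\mathfrak q$,
respectively. Then $P$ and $Q$ are effective and have disjoint
supports. Put $D=K_W-\pi^*(K_X+\Delta)-E-tC$ and
$$
\mathcal L=\mathcal O_W(\lceil D\rceil),\qquad
\mathcal L_\lambda=
\mathcal O_W(\lceil D-\lambda P-(t-\lambda)Q\rceil).
$$
We have to show that
$\pi_*\mathcal L=\sum_\lambda\pi_*\mathcal L_\lambda$.

Choose $0=\lambda_0<\dots<\lambda_k=t$ such that $\mathcal L_\lambda$
is equal to a fixed sheaf $\mathcal M_j$ for
$\lambda_{j-1}<\lambda<\lambda_j$. Since the round-up is continuous
from the left, the following hold for $1\leq j<k$.
\begin{itemize}
\item[(i)] Outside $\Supp Q$, we have $\mathcal M_1=\mathcal L$ and
$\mathcal L_{\lambda_j}=\mathcal M_{j+1}\subset\mathcal M_j$.
\item[(ii)] Outside $\Supp P$, we have $\mathcal M_k=\mathcal L$ and
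$\mathcal L_{\lambda_j}=\mathcal M_j\subset\mathcal M_{j+1}$.
\end{itemize}
These two open sets cover $W$. Therefore the sequence
$$
0\to\bigoplus_{j=1}^{k-1}\mathcal L_{\lambda_j}\to
\bigoplus_{j=1}^{k}\mathcal M_j\to\mathcal L\to0
$$
is exact, where $h\in\mathcal L_{\lambda_j}$ is sent to
$(h,-h)\in\mathcal M_j\oplus\mathcal M_{j+1}$ and the last map is the
sum. The divisor
$$
-\pi^*(K_X+\Delta)-E-\lambda(C+P)-(t-\lambda)(C+Q)
$$
is $\pi$-nef. So $R^1\pi_*\mathcal L_{\lambda}=0$ by the relative
Kawamata--Viehweg vanishing theorem, and
$\bigoplus_j\pi_*\mathcal M_j\to\pi_*\mathcal L$ is surjective.
\end{proof}

For the rest of this section we work in the setting of Lemma
\ref{main-lem}. By definition, $c_f(\fa^k)=c_f(\fa)/k$, and
$c_f(\fa)\leq c_f(\fb)$ if $\fa\subset\fb$. Lemma \ref{trace} shows
that
\begin{equation}\label{pullback}
c_f(\fb S)=\lct(Y,B;\fb)
\end{equation}
for every $\fm_y$-primary ideal $\fb\subset\mathcal O_{Y,y}$. Hence
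$0<c_f(\fa)<\infty$ for every $\fn$-primary ideal $\fa\subset S$.

Following \cite{xz}, for $\fn$-primary ideals $\fa$ and $\fb$ we put
$$
(\fa\boxplus\fb)_m=\sum_{i=0}^m\fa^i\cap\fb^{m-i}.
$$
This is a decreasing sequence of ideals to which (B) applies. Xu and
Zhuang proved the next inequality for log canonical thresholds on klt
pairs. Their argument uses that a sum of proper ideals of a local ring
is proper. It does not apply to sub-pairs, because a sum of fractional
ideals may contain $1$ even if no summand does. Taking traces removes
this difficulty.

\begin{lem}\label{subadd}
For $\fn$-primary ideals $\fa,\fb\subset S$ and $m\geq1$,
$$
m\cdot c_f\bigl((\fa\boxplus\fb)_m\bigr)\leq c_f(\fa)+c_f(\fb).
$$
\end{lem}

\begin{proof}
Suppose that $mt>c_f(\fa)+c_f(\fb)$. We apply Lemma \ref{sum} to
$\fd_i=\fa^i\cap\fb^{m-i}$. The summand indexed by $(t_0,\dots,t_m)$
is contained in
$$
\J(X,\Delta;\fa^\lambda)\cap\J(X,\Delta;\fb^\mu),\qquad
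\lambda=\sum_i it_i,\quad \mu=\sum_i(m-i)t_i.
$$
As $\lambda+\mu=mt$, either $\lambda>c_f(\fa)$ or $\mu>c_f(\fb)$. In
both cases the trace of this summand lies in $\fm_y$. Since the trace
is additive, $\Tr_f\J(X,\Delta;(\fa\boxplus\fb)_m^t)\subset\fm_y$.
\end{proof}

\section{Convexity of multiplicities}\label{sec-mult}

Multiplicities are convex with respect to the operation $\boxplus$ by
\cite{xz} and \cite{blq}. We need to know that two ideals are close to
each other when the convexity inequality is almost an equality. As in
those papers, the proof uses a basis adapted to two filtrations.

\begin{lem}\label{convex}
Let $S$ be the semi-local ring of a normal $n$-dimensional variety at
finitely many closed points. Let $\fa$ and $\fb$ be $\fn$-primary
ideals with the same multiplicity $e$. Put
$$
\fc_m=(\fa\boxplus\fb)_m,\qquad \fd_m=\fa^m\cap\fb^m,\qquad
e'=2^ne(\fc_\bullet).
$$
Then $e'\leq e$ and
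$$
e(\fd_\bullet)\leq e+\sqrt{e^2-e'^2}.
$$
\end{lem}

\begin{proof}
For $i,j\geq0$, put
$$
d_{ij}=\dim_{\mathbb C}\frac{\fa^i\cap\fb^j}
{(\fa^{i+1}\cap\fb^j)+(\fa^i\cap\fb^{j+1})}.
$$
We claim that the colengths of $\fa^m$, $\fb^m$, $\fc_m$ and $\fd_m$
are the sums of the $d_{ij}$ over the regions
\begin{equation}\label{regions}
i<m,\qquad j<m,\qquad i+j<m,\qquad \min\{i,j\}<m,
\end{equation}
respectively. Fix $m$, and choose $M\geq m$ with $\fa^M\subset\fb^m$
and $\fb^M\subset\fa^m$. Then $d_{ij}=0$ if $\min\{i,j\}<m$ and
$\max\{i,j\}\geq M$. The finite-dimensional vector space $S/\fd_M$ has
a basis adapted to both flags $(\fa^i)_{i\leq M}$ and
$(\fb^j)_{j\leq M}$. Give each basis vector the bidegree $(i,j)$, where
$i,j\leq M$ are maximal such that it lies in $\fa^i\cap\fb^j$. For
$i,j<M$ there are exactly $d_{ij}$ vectors of bidegree $(i,j)$, and
every vector with $\min\{i,j\}<m$ has $i,j<M$. Each of the four ideals
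contains $\fd_M$, and its image is spanned by the basis vectors outside
the corresponding region. This proves the claim.

For a decreasing sequence $\fg_\bullet$ as in (B), with $\fg_0=S$, and
for $s>0$, summation by parts gives
\begin{align*}
P_{\fg}(s)&:=\sum_{m\geq0}\ell(\fg_m/\fg_{m+1})\exp(-sm)\\
&=(\exp(s)-1)\sum_{m\geq1}\ell(S/\fg_m)\exp(-sm).
\end{align*}
Hence $s^nP_\fg(s)\to e(\fg_\bullet)$ as $s\to0$. Put
$u_i=\exp(-si/2)$. By \eqref{regions}, as $s\to0$ we have
\begin{gather*}
s^n\sum d_{ij}u_i^2\to e,\qquad s^n\sum d_{ij}u_j^2\to e,\\
s^n\sum d_{ij}u_iu_j=s^nP_\fc(s/2)\to e',\qquad
s^n\sum d_{ij}\max\{u_i^2,u_j^2\}\to e(\fd_\bullet).
\end{gather*}
In particular, $s^n\sum d_{ij}(u_i\pm u_j)^2\to2(e\pm e')$, and so
$e'\leq e$. We now multiply the identity
$$
2\max\{u_i^2,u_j^2\}=u_i^2+u_j^2+|u_i-u_j|(u_i+u_j)
$$
by $s^nd_{ij}$, sum over $i$ and $j$, and apply the Cauchy--Schwarz
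inequality to the last term. In the limit we obtain
$$
2e(\fd_\bullet)\leq2e+\sqrt{2(e-e')\cdot2(e+e')},
$$
as required.
\end{proof}

\section{Main lemma}\label{sec-main}

On a Galois cover, an ideal that almost minimizes $c_f^n\cdot e$ turns
out to be almost invariant. This reduces the inequality to ideals
coming from $Y$.

\begin{proof}[Proof of {\em Lemma \ref{main-lem}}]
Put $R=\mathcal O_{Y,y}$ and $V=\hvol(y,Y,B)$. In Steps 1 and 2, we
assume that $f$ is Galois with group $G$.

\smallskip
\noindent{\em Step} 1. We prove the inequality for a $G$-invariant
$\fn$-primary ideal $\fg$.

Put $N=d!$ and $\fb=\fg^N\cap R$. The ideal $\fb$ is $\fm_y$-primary.
Every $h\in\fg$ is a root of
$$
\prod_{\sigma\in G}(T-\sigma h)=T^d+a_1T^{d-1}+\dots+a_d,
$$
where $a_j\in\fg^j\cap R$, so that $a_j^{N/j}\in\fb$. Thus, for every
valuation $v$ that is nonnegative on $S$,
$$
v(h)\geq\min_j\frac{v(a_j)}{j}\geq\frac{v(\fb S)}{N}.
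$$
Since also $\fb S\subset\fg^N$, the ideals $\fb S$ and $\fg^N$ have
the same integral closure. Therefore
$N^ne(\fg)=e(\fb S)=d\cdot e(\fb)$, and $c_f(\fg)=N\lct(Y,B;\fb)$ by
\eqref{pullback}. It follows from (A) that
$$
c_f(\fg)^ne(\fg)=d\cdot\lct(Y,B;\fb)^ne(\fb)\geq dV.
$$

\smallskip
\noindent{\em Step} 2. Let $\nu$ be the infimum of $c_f(\fa)^ne(\fa)$
over all $\fn$-primary ideals. We prove that $\nu\geq dV$.

Take an $\fn$-primary ideal $\fa$, and put $c=c_f(\fa)$, $e=e(\fa)$
and $\nu'=c^ne$. Let $\sigma\in G$. Since $\Delta$ and $\Tr_f$ are
$G$-invariant, we have $c_f(\sigma\fa)=c$. Of course
$e(\sigma\fa)=e$. Put $\fc_m=(\fa\boxplus\sigma\fa)_m$. By Lemma
\ref{subadd},
$$
\nu\leq c_f(\fc_m)^ne(\fc_m)\leq(2c)^n\frac{e(\fc_m)}{m^n}.
$$
Letting $m\to\infty$, we get $c^n\cdot2^ne(\fc_\bullet)\geq\nu$. Hence
Lemma \ref{convex} gives
\begin{equation}\label{close}
c^n\lim_{m\to\infty}
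\frac{n!\,\ell\bigl(\fa^m/(\fa^m\cap\sigma\fa^m)\bigr)}{m^n}
\leq\sqrt{\nu'^2-\nu^2}.
\end{equation}

Now put $\fg_m=\bigcap_{\sigma\in G}\sigma\fa^m$. These ideals are
$G$-invariant and $\fn$-primary, and $\fg_l\fg_m\subset\fg_{l+m}$. The
module $\fa^m/\fg_m$ embeds into
$\bigoplus_\sigma\fa^m/(\fa^m\cap\sigma\fa^m)$. So \eqref{close}
implies that
$$
c^ne(\fg_\bullet)\leq\nu'+d\sqrt{\nu'^2-\nu^2}.
$$
On the other hand, $c_f(\fg_m)\leq c/m$ because $\fg_m\subset\fa^m$.
By Step 1, $c^ne(\fg_m)/m^n\geq dV$ for every $m$. Using (B), we
conclude that
$$
dV\leq\nu'+d\sqrt{\nu'^2-\nu^2}.
$$
We can choose $\fa$ with $\nu'$ arbitrarily close to $\nu$. Thus
$dV\leq\nu$.

\smallskip
\noindent{\em Step} 3. We treat the general case.

Let $g:Z\to Y$ be the normalization of $Y$ in a Galois closure of
$\mathbb C(X)/\mathbb C(Y)$, and write $g=f\circ p$. Let $S'$ be the
semi-local ring of $Z$ at $g^{-1}(y)$. Since
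$\Tr_g=\Tr_f\circ\Tr_p$, Lemma \ref{trace} shows that
$c_g(\fa S')\leq c_f(\fa)$. Moreover,
$e(\fa S')=\deg p\cdot e(\fa)$. By Step 2 for $g$,
$$
\deg p\cdot c_f(\fa)^ne(\fa)\geq c_g(\fa S')^ne(\fa S')
\geq\deg p\cdot dV.
$$
This completes the proof.
\end{proof}

\section{Canonical bundle formula and volumes}\label{sec-cbf}

Let $f:X\to Y$ be a finite surjective morphism of degree $d$ between
normal varieties, and let $(X,\Delta)$ be a klt pair. We no longer
assume that $f$ is crepant. Put
\begin{equation}\label{gamma}
\Gamma=\frac1d f_*(R_f+\Delta).
\end{equation}
This effective $\mathbb Q$-divisor is the boundary constructed by
Fujino and Gongyo in the proof of \cite[Lemma 1.1]{fg}. If
$K_X+\Delta=f^*(K_Y+B)$, then $\Gamma=B$. For divisorial valuations,
the next lemma restates their computation of coefficients.

\begin{lem}\label{average}
The divisor $K_Y+\Gamma$ is $\mathbb Q$-Cartier. Let $w$ be a
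nontrivial quasi-monomial valuation with center on $Y$, and let
$v_1,\dots,v_k$ be its extensions to $\mathbb C(X)$. Then there are
positive integers $n_i$ with $\sum n_i=d$ such that
$$
A_{Y,\Gamma}(w)=\sum_{i=1}^k\frac{n_i}{d}A_{X,\Delta}(v_i).
$$
In particular, $(Y,\Gamma)$ is klt.
\end{lem}

\begin{proof}
Take a nonzero rational form $\omega$ of top degree on $Y$, and put
$K_Y=\dv\omega$ and $K_X=\dv f^*\omega$. Locally on $Y$, we can write
$m(K_X+\Delta)=\dv h$ with $m>0$. Pushing forward, we get
$md(K_Y+\Gamma)=\dv\Nm(h)$, where $\Nm$ is the norm. This proves the
first assertion.

Suppose that $w=\ord_E$. Then $v_i=\ord_{F_i}/r_i$ for a prime divisor
$F_i$ with ramification index $r_i$. Put
$n_i=r_i[\mathbb C(F_i):\mathbb C(E)]$, so that $\sum n_i=d$ and
$w(\Nm(h))=\sum n_iv_i(h)$. As
$1+\ord_{F_i}(f^*\omega)=r_i(1+\ord_E\omega)$, we have
\begin{align*}
A_{X,\Delta}(v_i)&=1+\ord_E\omega-\frac{v_i(h)}{m},\\
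A_{Y,\Gamma}(w)&=1+\ord_E\omega-\frac{w(\Nm(h))}{md}.
\end{align*}
The formula follows for divisorial valuations.

In general, take a log resolution $Y'$ of $(Y,\Gamma)$ and a simple
normal crossing divisor $E$ on $Y'$ which contains the exceptional
locus and the strict transform of $\Supp\Gamma$. We can choose them so
that $w=w_\alpha$ is the monomial valuation with weights
$\alpha\in\mathbb R_{>0}^r$ at the generic point $\eta$ of a stratum
of $E$. The normalization $X'$ of $Y'$ in $\mathbb C(X)$ is \'etale
over $Y'\setminus E$, so $X'\to Y'$ is toroidal by Abhyankar's lemma.
Hence, for every $\beta\in\mathbb R_{>0}^r$, the valuation $w_\beta$
has exactly one extension centered at each point $\xi_i$ over $\eta$,
and this extension is toroidal. Let $n_i$ be the degree of
$\widehat{\mathcal O}_{X',\xi_i}$ over
$\widehat{\mathcal O}_{Y',\eta}$. With these coefficients, both sides
of the formula for $w_\beta$ are linear in $\beta$. They agree for
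rational $\beta$ by the divisorial case, and hence for $\beta=\alpha$.
\end{proof}

\begin{thm}\label{upper}
Let $x\in X$ and $y\in Y$ be closed points with $f^{-1}(y)=\{x\}$.
Then
$$
\hvol(x,X,\Delta)\leq d\cdot\hvol(y,Y,\Gamma).
$$
\end{thm}

\begin{proof}
Let $\fb$ be an $\fm_y$-primary ideal, and put $S=\mathcal O_{X,x}$.
By Lemma \ref{average}, every divisorial valuation $w$ centered at $y$
has an extension $v$ with $A_{X,\Delta}(v)\leq A_{Y,\Gamma}(w)$. Thus
$\lct(X,\Delta;\fb S)\leq\lct(Y,\Gamma;\fb)$. Since
$e(\fb S)=d\cdot e(\fb)$, the inequality follows from (A).
\end{proof}

\section{Finite degree formula}\label{sec-formula}

We are ready to prove Theorem \ref{main-in}. First we compare it with
earlier results.

\begin{rem}
The inequality $\leq$ in Theorem \ref{main-in} is elementary and well
known. Li and Xu \cite{lx1} proved the equality for quasi-\'etale
covers of singularities on Gromov--Hausdorff limits of
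K\"ahler--Einstein Fano manifolds. Xu and Zhuang
\cite[Theorem 1.3]{xz} proved it for all Galois morphisms, as a
consequence of the uniqueness of the minimizing valuation. By applying
their theorem twice, one also covers the case where the crepant
boundary on the Galois closure is effective. We do not know of an
earlier proof without this condition.

In positive characteristic, Carvajal-Rojas, Schwede and Tucker
\cite{cst} proved the analogous rule for the $F$-signature with no
Galois assumption. The inclusion $\Tr_f(\fm_x)\subset\fm_y$ used below
is also a key point of their proof.
\end{rem}

\begin{proof}[Proof of {\em Theorem \ref{main-in}}]
Put $d=\deg f$ and $n=\dim X$. By Theorem \ref{upper}, it remains to
prove that $\hvol(x,X,\Delta)\geq d\cdot\hvol(y,Y,B)$.

Let $S'$ be the semi-local ring of the Galois closure at the points
over $y$, and let $\fn'$ be its Jacobson radical. All these points lie
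over $x$, so $\fm_x\subset\fn'$. As $\fn'$ is Galois invariant,
$$
\Tr_f(\fm_x)\subset\fn'\cap\mathcal O_{Y,y}=\fm_y.
$$
Let $\fa$ be an $\fm_x$-primary ideal. Because $\Delta$ is effective,
$\J(X,\Delta;\fa^t)$ is contained in $\mathcal O_{X,x}$. For
$t\geq\lct(X,\Delta;\fa)$ it does not contain $1$, and so it is
contained in $\fm_x$. Therefore $c_f(\fa)\leq\lct(X,\Delta;\fa)$. By
Lemma \ref{main-lem},
$$
\lct(X,\Delta;\fa)^ne(\fa)\geq c_f(\fa)^ne(\fa)
\geq d\cdot\hvol(y,Y,B).
$$
We take the infimum over $\fa$ and apply (A).
\end{proof}

The following example shows that the Galois closure can leave the klt
category even when $X$ and $Y$ are smooth surfaces.

\begin{ex}\label{example}
Define $f:\mathbb A^2\to\mathbb A^2$ by
$$
(s,t)\mapsto(a,b)=(s^3(t-s)^2,\,t^5).
$$
It is finite of degree $25$, and $R_f=\dv(t^4s^2(t-s)(3t-5s))$. Put
$$
B=\tfrac23\{a=0\}+\tfrac12\{3125a=108b\}+\tfrac45\{b=0\}.
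$$
The coefficients add up to $59/30<2$, so $(\mathbb A^2,B)$ is klt. The
pull-back of the second line is $2\{3t=5s\}+L_1+L_2+L_3$ for three
further distinct lines $L_i$. Hence
$$
\Delta=f^*B-R_f=\tfrac13\{s=t\}+\tfrac12(L_1+L_2+L_3)
$$
is effective, and Theorem \ref{main-in} applies.

The induced map $\mathbb P^1\to\mathbb P^1$ is $z\mapsto z^3(1-z)^2$.
Its Galois closure $C\to\mathbb P^1$ has group $\mathfrak S_5$ and
ramification indices $6$, $2$ and $5$. So $C$ has genus $9$. Let $Z$
be the Galois closure of $f$. The order of vanishing at the origin is
trivial on $\mathbb C(a/b)$. Thus it extends to a divisorial valuation
of $\mathbb C(Z)$ whose residue field contains $\mathbb C(C)$. It
follows that $Z$ has a non-rational singularity, and $(Z,\Theta)$ is
not klt for any effective $\Theta$.
\end{ex}

Xu and Zhuang used the Galois case to bound the order of the local
fundamental group of the smooth locus of a klt singularity
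\cite[Corollary 1.4]{xz}. Theorem \ref{main-in} gives the same bound
for covers whose ramification indices are merely bounded from above,
with no divisibility condition.

\begin{cor}\label{degree}
Let $(Y,B)$ be a klt pair of dimension $n$. Let $f:X\to Y$ be a finite
surjective morphism from a normal variety, and let $x$ and $y$ be
closed points with $f^{-1}(y)=\{x\}$. For a prime divisor
$D\subset X$, let $r_D$ be its ramification index and let $b_D$ be the
coefficient of $f(D)$ in $B$. Assume that $r_D(1-b_D)\leq1$ for every
$D$. Then
$$
\deg f\leq\frac{n^n}{\hvol(y,Y,B)}.
$$
Equality holds if and only if $X$ is smooth at $x$ and
$r_D(1-b_D)=1$ for every $D$ through $x$.
\end{cor}

\begin{proof}
The coefficient of $D$ in $\Delta=f^*B-R_f$ is $1-r_D(1-b_D)\geq0$. So
$(X,\Delta)$ is a klt pair. By \cite[Theorem A.4]{liuxu}, we have
$\hvol(x,X,\Delta)\leq n^n$, with equality exactly when $x$ is a
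smooth point outside $\Supp\Delta$. Now apply Theorem \ref{main-in}.
\end{proof}

\section{Minimizing valuations}\label{sec-min}

The infimum defining the normalized volume is attained \cite{blum}.
The minimizer is quasi-monomial \cite{xu} and unique up to scaling
\cite{xz}. With these results, which have not been used so far, we can
describe the case of equality in Theorem \ref{upper}.

\begin{thm}\label{minimizer}
In the setting of {\em Theorem \ref{upper}}, let $v$ be a minimizer
for $x\in(X,\Delta)$, and let $w$ be its restriction to
$\mathbb C(Y)$. The following conditions are equivalent.
\begin{itemize}
\item[(i)] $\hvol(x,X,\Delta)=d\cdot\hvol(y,Y,\Gamma)$.
\item[(ii)] $v$ is the only extension of $w$ to $\mathbb C(X)$.
\end{itemize}
If they hold, then $w$ is a minimizer for $y\in(Y,\Gamma)$. They
always hold when $K_X+\Delta=f^*(K_Y+\Gamma)$.
\end{thm}

\begin{proof}
Put $S=\mathcal O_{X,x}$. Assume (i). Let $u$ be a minimizer for
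$y\in(Y,\Gamma)$, and let $u_1,\dots,u_k$ be its extensions. Since
$\fa_m(u)S\subset\fa_m(u_i)$, we have $\vol(u_i)\leq d\cdot\vol(u)$ by
(B). Hence
\begin{align*}
d\cdot A_{Y,\Gamma}(u)^n\vol(u)=\hvol(x,X,\Delta)
&\leq A_{X,\Delta}(u_i)^n\vol(u_i)\\
&\leq d\cdot A_{X,\Delta}(u_i)^n\vol(u).
\end{align*}
So $A_{X,\Delta}(u_i)\geq A_{Y,\Gamma}(u)$ for every $i$. By Lemma
\ref{average}, equality holds for every $i$. Thus every $u_i$ is a
minimizer, and is proportional to $v$. As the $u_i$ have the same
restriction, $k=1$. This proves (ii) and shows that $w$ is
proportional to $u$.

Conversely, assume (ii). The valuation $w$ is quasi-monomial because
$v$ is. By Lemma \ref{average}, $A_{Y,\Gamma}(w)=A_{X,\Delta}(v)$. Let
$h\in\fa_m(v)$. By (ii), a fixed extension of $w$ to the Galois
closure has value at least $m$ on every conjugate of $h$. So the
characteristic polynomial $T^d+a_1T^{d-1}+\dots+a_d$ of $h$ satisfies
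$a_j\in\fa_{jm}(w)$. Put $N=d!$. As in Step 1 of Section
\ref{sec-main}, the ideal $\fa_m(v)^N$ lies in the integral closure of
$\fa_{Nm}(w)S$. Therefore
$$
N^ne(\fa_m(v))\geq d\cdot e(\fa_{Nm}(w)).
$$
Dividing by $(Nm)^n$ and letting $m\to\infty$, we get
$\vol(v)\geq d\cdot\vol(w)$. Thus
$$
\hvol(x,X,\Delta)\geq d\cdot A_{Y,\Gamma}(w)^n\vol(w)
\geq d\cdot\hvol(y,Y,\Gamma),
$$
and (i) follows from Theorem \ref{upper}. The last assertion is
Theorem \ref{main-in}.
\end{proof}

\section{Finite degree formula:~global version}\label{sec-global}

A {\em log Fano pair} is a projective klt pair $(X,\Delta)$ such that
$L=-(K_X+\Delta)$ is ample. For a prime divisor $E$ on a resolution
$\mu:X'\to X$, put
$$
S_L(\ord_E)=\frac1{\vol(L)}\int_0^\infty\vol(\mu^*L-tE)\,dt,
$$
and extend $S_L$ to divisorial valuations by homogeneity. The
{\em stability threshold} $\delta(X,\Delta)$ is the infimum of
$A_{X,\Delta}(v)/S_L(v)$ over these valuations. The pair is
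K-semistable if and only if $\delta(X,\Delta)\geq1$ (see \cite{bj}).
We need two more results.
\begin{itemize}
\item[(C)] Let $r>0$ be an integer such that $rL$ is Cartier. Equip
the cone $\Spec\bigoplus_mH^0(X,mrL)$ with the cone over $\Delta$.
This is a klt pair, and $(X,\Delta)$ is K-semistable if and only if
the normalized volume of the vertex is $\vol(L)/r$
(\cite{li1}, \cite{ll}, \cite{lx2}).
\item[(D)] If $\delta=\delta(X,\Delta)<1$, then $\delta$ is rational,
and there is an effective $\mathbb Q$-divisor $D\sim_{\mathbb Q}L$
such that $(X,\Delta+(1-\delta)D)$ is a K-semistable log Fano pair
(\cite[Theorems 1.2 and 1.8]{lxz}).
\end{itemize}

\begin{thm}\label{global}
Let $(X,\Delta)$ be a log Fano pair, and let $f:X\to Y$ be a finite
surjective morphism onto a normal projective variety. Assume that
$K_X+\Delta$ is $\mathbb Q$-linearly equivalent to the pull-back of a
$\mathbb Q$-Cartier $\mathbb Q$-divisor on $Y$. Define $\Gamma$ by
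\eqref{gamma}. Then $(Y,\Gamma)$ is a log Fano pair and
$$
\delta(Y,\Gamma)\geq\delta(X,\Delta).
$$
If moreover $K_X+\Delta=f^*(K_Y+\Gamma)$, then
$$
\min\{1,\delta(X,\Delta)\}=\min\{1,\delta(Y,\Gamma)\}.
$$
In particular, a crepant finite cover of a K-semistable log Fano pair
by a log Fano pair is K-semistable.
\end{thm}

\begin{rem}
The descent of K-semistability along crepant finite morphisms is due to
Fujita \cite{fujita}. Its ascent along Galois morphisms was proved by
Liu and Zhu \cite{lz} and by Zhuang \cite{zhuang}. In this global
setting one can also approach ascent analytically, by pulling back
twisted K\"ahler--Einstein metrics. The argument below is algebraic.
\end{rem}

\begin{proof}[Proof of {\em Theorem \ref{global}}]
Put $d=\deg f$ and $L=-(K_Y+\Gamma)$. Pushing forward the given linear
equivalence, we see that $-(K_X+\Delta)\sim_{\mathbb Q}f^*L$. So $L$
is ample, and $(Y,\Gamma)$ is log Fano by Lemma \ref{average}.

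Let $E$ be a prime divisor on a resolution $\mu:Y'\to Y$, and put
$w=\ord_E$. By Lemma \ref{average}, $w$ has an extension
$v=\ord_F/r_F$ with $A_{X,\Delta}(v)\leq A_{Y,\Gamma}(w)$. Take a
resolution $X'$ of $X$ on which $F$ appears and such that $f$ induces
a morphism $f':X'\to Y'$. Since $r_FF\leq f'^*E$,
$$
\vol(f'^*\mu^*L-tr_FF)\geq\vol(f'^*(\mu^*L-tE))
=d\cdot\vol(\mu^*L-tE)
$$
for $t\geq0$. Thus $S_{f^*L}(v)\geq S_L(w)$, and
$$
A_{Y,\Gamma}(w)\geq A_{X,\Delta}(v)\geq\delta(X,\Delta)S_L(w).
$$
This proves the first inequality.

From now on, let $f$ be crepant. Suppose first that $(Y,\Gamma)$ is
K-semistable. Choose $r$ such that $rL$ is Cartier. The morphism $f$
induces a finite morphism of degree $d$ from the cone over $(X,rf^*L)$
to the cone over $(Y,rL)$, and the vertex is the only point over the
vertex. Outside the vertices, it is the base change of $f$ by a
$\mathbb G_m$-bundle. So it is crepant for the cones over $\Delta$ and
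$\Gamma$. By Theorem \ref{main-in} and (C), the vertex of the first
cone has normalized volume $d\cdot\vol(L)/r=\vol(f^*L)/r$. By (C)
again, $(X,\Delta)$ is K-semistable.

Finally, suppose that $\delta=\delta(Y,\Gamma)<1$, and take $D$ on $Y$
as in (D). The previous paragraph applies to the crepant morphism
$$
(X,\Delta+(1-\delta)f^*D)\to(Y,\Gamma+(1-\delta)D).
$$
Hence the first pair is K-semistable. Its anti-log canonical divisor
is $\mathbb Q$-linearly equivalent to $\delta f^*L$. For every
divisorial valuation $v$ over $X$, we obtain
$$
A_{X,\Delta}(v)\geq A_{X,\Delta+(1-\delta)f^*D}(v)
\geq\delta\,S_{f^*L}(v).
$$
Therefore $\delta(X,\Delta)\geq\delta$, and equality holds by the
first inequality.
\end{proof}

\begin{thebibliography}{LiuX}

\bibitem[BST]{bst}
M.~Blickle, K.~Schwede, K.~Tucker,
$F$-singularities via alterations,
Amer. J. Math. \textbf{137} (2015), 61--109.

\bibitem[B]{blum}
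H.~Blum,
Existence of valuations with smallest normalized volume,
Compos. Math. \textbf{154} (2018), 820--849.

\bibitem[BJ]{bj}
H.~Blum, M.~Jonsson,
Thresholds, valuations, and K-stability,
Adv. Math. \textbf{365} (2020), 107062.

\bibitem[BLQ]{blq}
H.~Blum, Y.~Liu, L.~Qi,
Convexity of multiplicities of filtrations on local rings,
Compos. Math. \textbf{160} (2024), 878--914.

\bibitem[CST]{cst}
J.~Carvajal-Rojas, K.~Schwede, K.~Tucker,
Fundamental groups of $F$-regular singularities via $F$-signature,
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{51} (2018), 993--1016.

\bibitem[C]{cutkosky}
S.~D.~Cutkosky,
Multiplicities associated to graded families of ideals,
Algebra Number Theory \textbf{7} (2013), 2059--2083.

\bibitem[FG]{fg}
O.~Fujino, Y.~Gongyo,
On canonical bundle formulas and subadjunctions,
Michigan Math. J. \textbf{61} (2012), 255--264.

\bibitem[F]{fujita}
K.~Fujita,
Uniform K-stability and plt blowups of log Fano pairs,
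Kyoto J. Math. \textbf{59} (2019), 399--418.

\bibitem[JM]{jow}
S.-Y.~Jow, E.~Miller,
Multiplier ideals of sums via cellular resolutions,
Math. Res. Lett. \textbf{15} (2008), 359--373.

\bibitem[KM]{km}
J.~Koll\'ar, S.~Mori,
{\em Birational geometry of algebraic varieties},
Cambridge Tracts in Mathematics \textbf{134}, 1998.

\bibitem[LM]{lm}
R.~Lazarsfeld, M.~Musta\c{t}\u{a},
Convex bodies associated to linear series,
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 783--835.

\bibitem[L1]{li1}
C.~Li,
K-semistability is equivariant volume minimization,
Duke Math. J. \textbf{166} (2017), 3147--3218.

\bibitem[L2]{li2}
C.~Li,
Minimizing normalized volumes of valuations,
Math. Z. \textbf{289} (2018), 491--513.

\bibitem[LL]{ll}
C.~Li, Y.~Liu,
K\"ahler--Einstein metrics and volume minimization,
Adv. Math. \textbf{341} (2019), 440--492.

\bibitem[LLX]{llx}
C.~Li, Y.~Liu, C.~Xu,
A guided tour to normalized volume,
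{\em Geometric analysis}, 167--219,
Progr. Math. \textbf{333}, Birkh\"auser, 2020.

\bibitem[LX1]{lx1}
C.~Li, C.~Xu,
Stability of valuations: higher rational rank,
Peking Math. J. \textbf{1} (2018), 1--79.

\bibitem[LX2]{lx2}
C.~Li, C.~Xu,
Stability of valuations and Koll\'ar components,
J. Eur. Math. Soc. \textbf{22} (2020), 2573--2627.

\bibitem[Liu]{liu}
Y.~Liu,
The volume of singular K\"ahler--Einstein Fano varieties,
Compos. Math. \textbf{154} (2018), 1131--1158.

\bibitem[LiuX]{liuxu}
Y.~Liu, C.~Xu,
K-stability of cubic threefolds,
Duke Math. J. \textbf{168} (2019), 2029--2073.

\bibitem[LXZ]{lxz}
Y.~Liu, C.~Xu, Z.~Zhuang,
Finite generation for valuations computing stability thresholds and
applications to K-stability,
Ann. of Math. (2) \textbf{196} (2022), 507--566.

\bibitem[LZ]{lz}
Y.~Liu, Z.~Zhu,
Equivariant K-stability under finite group action,
Internat. J. Math. \textbf{33} (2022), 2250007.

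\bibitem[M]{mustata}
M.~Musta\c{t}\u{a},
The multiplier ideals of a sum of ideals,
Trans. Amer. Math. Soc. \textbf{354} (2002), 205--217.

\bibitem[T]{takagi}
S.~Takagi,
Formulas for multiplier ideals on singular varieties,
Amer. J. Math. \textbf{128} (2006), 1345--1362.

\bibitem[X]{xu}
C.~Xu,
A minimizing valuation is quasi-monomial,
Ann. of Math. (2) \textbf{191} (2020), 1003--1030.

\bibitem[XZ]{xz}
C.~Xu, Z.~Zhuang,
Uniqueness of the minimizer of the normalized volume function,
Camb. J. Math. \textbf{9} (2021), 149--176.

\bibitem[Z]{zhuang}
Z.~Zhuang,
Optimal destabilizing centers and equivariant K-stability,
Invent. Math. \textbf{226} (2021), 195--223.

\end{thebibliography}
\end{document}
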